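\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\h}{\hbar}
\newcommand{\p}{\partial}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}

\title{A mirror theorem for the entire cohomology of toric complete intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\footnotesize
Givental's mirror theorem describes the part of the quantum $\cD$-module of a non-negative toric complete intersection which comes from the ambient variety. We compute the whole module over the ambient parameters, for manifolds and orbifolds and with no condition on the first Chern class. It splits according to the faces of the Newton polytopes, and each summand is generated by explicit hypergeometric series. For every Batyrev--Borisov mirror pair we deduce that the quantum connection on the entire cohomology of one member is the Gauss--Manin connection on the entire cohomology of the other.
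\end{abstract}

{\bf 0. Introduction.}
Let $X$ be the projective toric orbifold given by a simplicial fan $\Sigma$ in a lattice $N$ and by lattice vectors $\rho_1,\dots,\rho_m$, one on each ray. We write $X_\sigma$ for the closed stratum of a cone $\sigma$, and $u_j$ for the class of the $j$-th toric divisor. Let $\Delta_1,\dots,\Delta_l$ be lattice polytopes in the dual space whose support functions $\varphi_a(k)=-\min_{\Delta_a}k$ are linear on the cones of $\Sigma$. They define non-negative line bundles $\cL_a$, pulled back from the coarse space of $X$, with Chern classes $v_a=\sum_j\varphi_a(\rho_j)u_j$. Choose sections $f_a$ of $\cL_a$ which are general, in the sense that every subcollection vanishes transversally on every torus orbit. Let $Y$ be their common zero locus. When $X$ is a manifold these are, up to deformation, the complete intersections studied by Givental \cite{Gi}. We make no assumption on $c_1(Y)$.

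The symbol $H(\cdot)$ stands for rational Chen--Ruan cohomology, in even and odd degrees. For a manifold it is the usual cohomology. Classes in $H(Y)$ restricted from $H(X)$ are called {\em ambient}. The quantum $\cD$-module of $Y$ at a point $\tau\in H(Y)$ is encoded by the operator $S_\tau$ on $H(Y)$ defined by
\[
\lan \eta',S_\tau\eta\ran=\lan\eta',\eta\ran+\sum_{(d,r)\ne(0,0)}\frac{q^d}{r!}
\Big\lan \frac{\eta'}{\h-\psi},\eta,\tau,\dots,\tau\Big\ran_{0,r+2,d}.
\]
Degrees $d$ are measured in $H_2(X)$. If $p=(p_i)$ is a basis of $H^2(X)$, then $e^{p\log q/\h}S_\tau$ transforms the quantum connection into the trivial one, and its value on $1$ is the $J$-function.

\medskip

Write each $k\in N$ as $\sum\kappa_j(k)\rho_j$, using only the rays of the smallest cone containing $k$. Fix a finite set $\Xi\subset N$, possibly empty, and variables $x_\xi$, $\xi\in\Xi$. For $k\in N$ put
\[
(*)\qquad I_k=\sum_{d,\nu}\frac{q^dx^\nu}{\nu!\,\h^{|\nu|}}\
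\prod_{a=1}^l\prod_{s=1}^{L_a}(v_a+s\h)\
\prod_{j=1}^m\frac{\prod_{s\le0}(u_j+s\h)}{\prod_{s\le D_j}(u_j+s\h)}\ {\bf 1}_{\sum\{-D_j\}\rho_j},
\]
\[
L_a=v_a\cdot d,\qquad D_j=u_j\cdot d-\kappa_j(k)-\sum_\xi\nu_\xi\kappa_j(\xi).
\]
In the $j$-th fraction $s\equiv D_j$ modulo $\ZZ$. The last factor is the unit of a twisted sector, and $\{\cdot\}$ is the fractional part. The sum is over those $d\in H_2(X,\QQ)$ and $\nu\in\ZZ_{\ge0}^\Xi$ for which the $\rho_j$ with $D_j\notin\ZZ_{\ge0}$ span a cone $\sigma$ of $\Sigma$. The $L_a$ are then non-negative integers. The uncancelled factors with $s=0$, together with the unit, form the class $[X_\sigma]$ in that sector.

The theorem of \cite{Gi}, as extended in \cite{CG,CCIT1,CCIT2,CCK}, provides a unique ambient class $\tau=\tau(q,x)$ with $\tau(0,0)=0$ such that $S_\tau^{-1}(I_0|_Y)$ has no negative powers of $\h$. It is called the {\em mirror map}. The theorem determines $S_\tau$ on ambient classes, and the resulting $\cD$-module is studied in \cite{Ir,MM}. Convexity assumptions have since been removed \cite{Wa,Zh}, and some further algebraic classes can be reached by changing the GIT presentation \cite{JSZ}. For complete intersections in projective space, primitive classes have been treated by recursions and algorithms \cite{Hu,ABPZ}. When the $v_a$ are not ample, however, $Y$ can have non-ambient classes in many degrees, with non-trivial quantum corrections. Our aim is a hypergeometric formula for $S_\tau$ on all of $H(Y)$.

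\medskip

For $A\subset\{1,\dots,l\}$ put
\[
Y_A=\{f_a=0,\ a\in A\}\subset X,\qquad e_A=\prod_{b\notin A}v_b,\qquad \Delta_A=\sum_{a\in A}\Delta_a .
\]
Let $\pi_A:X\to X_A$ be the map onto the toric variety of $\Delta_A$. The sections $f_a$, $a\in A$, descend to $X_A$. A {\em face} is a pair $\theta=(A,F)$, where $F$ is a non-empty face of $\Delta_A$. We allow $A=\emptyset$, in which case $\Delta_A$ is a point. We attach two vector spaces to each face.

Let $T_\theta\subset X_A$ be the torus orbit corresponding to $F$. Let $Z_\theta\subset T_\theta$ be given by the equations $f_a=0$, $a\in A$, and $Z_\theta^a\subset T_\theta$ by the same equations with the $a$-th one omitted. A {\em vanishing cycle} is a middle-dimensional homology class of $Z_\theta$ which becomes zero in $Z_\theta^a$ for every $a\in A$. The first space $V_\theta$ is the space of vanishing cycles modulo the kernel of the intersection form on it.

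Let $C_\theta\subset N_{\mathbb R}$ be the normal cone of $F$, with relative interior $C_\theta^\circ$. The cones of $\Sigma$ lying in $C_\theta$ form a fan in the linear span of $C_\theta$. It defines a toric orbifold $U_\theta$, projective over an affine toric variety. A splitting of $N$ identifies $U_\theta\times T_\theta$ with an open subset of $X$. Then $\pi_A^{-1}(T_\theta)=U_\theta^c\times T_\theta$, where $U_\theta^c$ is the union of the compact strata. Recall that $H(U_\theta)$ is spanned by classes of strata. The compactly supported cohomology $H_c(U_\theta)$ is the homology of $U_\theta^c$, taken sector by sector, and is spanned by the compact strata. The second space $H_\theta$ is $H_c(U_\theta)$ modulo the kernel of the form $\lan\alpha',e_A\alpha\ran$.

The product of a vanishing cycle $\gamma$ with a cycle $\alpha$ in $U_\theta^c$ is a cycle in $Y_A$. We denote by $\gamma\times\alpha\in H(Y)$ the restriction to $Y$ of its Poincar\'e dual.

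Finally, for $k\in N\cap C_\theta^\circ$ we define a series $I_k^\theta$ with values in $H_\theta$. Keep the terms of $(*)$ with
\[
\sigma\subset C_\theta\quad\text{and}\quad L_a=0\ \text{ for all } a\in A,
\]
and replace $[X_\sigma]$ in each of them by the cycle $X_\sigma\cap U_\theta$. This cycle is compact by Proposition 4.2.

\medskip

{\bf Theorem 0.1.} {\em
{\rm (a)} The maps $\gamma\otimes\alpha\mapsto\gamma\times\alpha$ define an isometry
\[
\bigoplus_\theta V_\theta\otimes H_\theta\ \cong\ H(Y).
\]

{\rm (b)} Let $\tau=\tau(q,x)$ be the mirror map. Then $S_\tau=\bigoplus_\theta 1\otimes S_\theta$ for some operators $S_\theta$ on $H_\theta$. The series $S_\theta^{-1}I_k^\theta$, $k\in N\cap C_\theta^\circ$, have no negative powers of $\h$ and generate $H_\theta[\h][[q,x]]$. Thus the hypergeometric series $\gamma\times I_k^\theta$ generate the entire quantum $\cD$-module of $Y$ along the mirror map.}

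\medskip

{\em Remarks.} 1) To compute $S_\theta$, use vectors $k$ with all $\kappa_j(k)\le1$. The constant terms of the corresponding $I_k^\theta$ are the compact strata, so some of them form a basis of $H_\theta$. The matrix of these series factors uniquely as $(1+O(1/\h))\cdot W(\h)$, with no negative powers of $\h$ in $W$. The first factor is $S_\theta$.

2) For large $\Xi$ the mirror map covers all ambient directions. Hence the theorem computes every primary genus $0$ invariant with at most two non-ambient insertions. For a connected Calabi--Yau $4$-fold with $H^1=0$ and ambient $H^2$, dimension count shows that this is the whole genus $0$ theory.

3) For $A=\emptyset$ we have $V_\theta=\QQ$ and $U_\theta=X$. This summand is the known mirror theorem, which our proof takes as input. If $X$ is a manifold and all $v_a$ are ample, only one more summand can occur, and the theorem says that $S_\tau$ is the identity on the vanishing cohomology.

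4) Decompositions like (a) go back to \cite{DK,BB2} for Hodge numbers and to \cite{BM} for the cohomology of Calabi--Yau hypersurfaces. The space $H_\theta$ is the narrow cohomology, in the sense of \cite{Sh}, of the total space of $\bigoplus_{b\notin A}\cL_b^{-1}$ over $U_\theta$. Series of the type $I_k$ appear in \cite{BH,Ir}. The new statement is (b).

\medskip

{\bf Example: a threefold with three planes.}
Let $X$ be the crepant resolution of $\mathbb P(1,1,1,3,3)$. The classes $u_j$ are $p_1,p_1,p_1,p_2,p_2,p_2-3p_1$. The Calabi--Yau hypersurface $Y$ of class $3p_2$ meets the exceptional divisor in three disjoint planes $E_1,E_2,E_3$. The divisors $\eta=\sum c_iE_i$ with $\sum c_i=0$ are orthogonal to the ambient classes.

They belong to an edge of the Newton polytope. Here $Z_\theta$ consists of three points, $U_\theta$ is the canonical bundle of $\mathbb P^2$, and $H_\theta$ has the basis $[\mathbb P^2]$, $p_1[\mathbb P^2]$. For $k=\rho_6$ we find
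\[
I_k^\theta=\sum_{d\ge0}(-q_1)^d\,\frac{\prod_{s=1}^{3d}(3p_1+s\h)}{\prod_{s=1}^d(p_1+s\h)^3}\,[\mathbb P^2]
=\Big(\omega_0(q_1)+\omega_1(q_1)\frac{p_1}{\h}\Big)[\mathbb P^2].
\]
Put $\tilde q=q_1e^{\omega_1/\omega_0}$; up to signs this is the mirror map of a plane cubic. Write $\tau=\tau_1p_1+\tau_2p_2$ and $Q_i=q_ie^{\tau_i}$. We have $\eta^2p_1=-3\sum c_i^2$ and $\eta^2p_2=0$. The coefficient of $1/\h$ in $\lan\eta,S_\tau\eta\ran$ therefore gives
\[
\sum_{0\ne\beta\in H_2(Y)}(\eta\cdot\beta)^2N_\beta\,Q_1^{p_1\cdot\beta}Q_2^{p_2\cdot\beta}
=3\,(c_1^2+c_2^2+c_3^2)\,\log\frac{Q_1}{\tilde q},
\]
where $N_\beta$ are the genus $0$ invariants of $Y$. Explicitly,
\[
3\log(Q_1/\tilde q)=27Q_1+54Q_2-\tfrac{405}{2}Q_1^2-432Q_1Q_2+81Q_2^2+\dots
\]
The pure $Q_1$ terms agree with the local invariants $3$ and $-45/8$ of $\mathbb P^2$. The other terms concern curves which do not lie in the planes. $\square$

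\medskip

We turn to mirror pairs. Suppose that the $\Delta_a$ form a nef-partition, that is, each contains $0$ and their sum is reflexive. Suppose also that $\sum_a\varphi_a(\rho_j)=1$ for all $j$. Then $Y$ is a Calabi--Yau orbifold; let $n$ be its dimension. Take for $\Xi$ the remaining lattice points with $\sum_a\varphi_a=1$. Let $\rho$ run over the $\rho_j$ and $\Xi$, and put
\[
g_a=1-\sum_{\rho:\ \varphi_a(\rho)=1}y_\rho t^\rho,\qquad
q^d=\prod_jy_j^{u_j\cdot d},\qquad x_\xi=y_\xi\prod_jy_j^{-\kappa_j(\xi)},
\]
where $y_j=y_{\rho_j}$. The Newton polytopes $\nabla_a$ of the $g_a$ form the dual nef-partition \cite{BB1}. Choose for it any toric orbifold satisfying the same conditions as $X$. For general $y$ the equations $g_a=0$ define in it the Batyrev--Borisov mirror $Y_y^\vee$.

\medskip

{\bf Theorem 0.2.} {\em For every nef-partition, the quantum connection on $H(Y)$ at $\h=1$, pulled back by the mirror map, converges for small $(q,x)$. Fix branches of $\log y_j$. Over the general points $y$ of this region there is, for every integer $e$, an isomorphism of flat bundles
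\[
\bigoplus_pH^{p,p+e}(Y)\ \cong\ H^{n+e}(Y_y^\vee)\otimes\CC ,
\]
with the Gauss--Manin connection on the right. It takes $\bigoplus_{p'\le p}H^{p',p'+e}(Y)$ to the term $F^{n-p}$ of the Hodge filtration.}

\medskip

{\em Remarks.} 5) Taking ranks gives the equality $h^{p,q}(Y)=h^{n-p,q}(Y^\vee)$ of \cite{BB2}. For the ambient part of a hypersurface the isomorphism was constructed by Iritani \cite{Ir}, who also compares integral structures; we do not treat those. Borisov \cite{Bo} constructed flat connections of hypergeometric type on a combinatorial model of the entire cohomology, and the shape of our answer is the one suggested by that model. For a large class of hypersurfaces there is another approach, through homological mirror symmetry \cite{GHHPS,GPS}.

6) Both theorems concern the whole fibre $H(Y)$, but the base consists of ambient directions. We do not compute invariants with three or more non-ambient insertions. In particular, non-toric K\"ahler parameters are seen only to second order, as in the example.

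\medskip

The proof of Theorem 0.1 occupies Sections 1--4. We show that the two-point correlators of $Y$ are induced by algebraic cycles on the fibre products $X\times_{X_A}X$. The same cycles act on $H(X)$, and their action there determines their action on each summand of $H(Y)$. The action on $H(X)$ is then read off from the equivariant form of the known mirror theorem. Theorem 0.2 is deduced in Section 5.

\medskip

{\bf 1. Vanishing cycles.}
For a variety $Z$ with quotient singularities let $PH^i(Z)=W_iH^i(Z)$ be the lowest weight part of its cohomology. Let $\bar Z$ be a projective compactification, and suppose that $\bar Z$ and its boundary divisors $\p_j$ have quotient singularities. By \cite{De} there is an exact sequence
\begin{equation}\label{gysin}
\bigoplus_jH^{i-2}(\p_j)\to H^i(\bar Z)\to PH^i(Z)\to0 .
\end{equation}

Fix a face $\theta=(A,F)$ and omit it from the notation $T$, $Z$, $Z^a$. Let $T^{cl}$ be the closure of $T$ in $X_A$, and $\bar T\to T^{cl}$ a projective toric resolution. Since the $f_a$ are general, the divisors $f_a=0$, $a\in A$, and the toric boundary of $\bar T$ have normal crossings. Let $\bar Z$ and $\bar Z^a$ be the closures in $\bar T$. Denote by $R\subset H^*(\bar Z)$ the span of the Gysin images of the boundary divisors and of the classes restricted from the $\bar Z^a$.

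\medskip

{\bf Proposition 1.1.} {\em We have $H^*(\bar Z)=R\oplus R^\perp$, and $R^\perp$ is the image of the space of vanishing cycles. Hence $V_\theta\cong R^\perp\cong H^*(\bar Z)/R$.}

{\em Proof.} The cases $A=\emptyset$ and $Z=\emptyset$ are trivial. Otherwise put $\delta=\dim Z$. We first show that $R$ contains $H^i(\bar Z)$ for $i\ne\delta$. For $i>\delta$ this follows from (\ref{gysin}), because $Z$ is affine.

Let $i<\delta$. Denote by $D$ the divisor $\prod_{a\in A}f_a=0$ in any of $T$, $\bar T$, $T^{cl}$. Duality for normal crossings, followed by excision, gives
\[
H^s(T,D)\cong H_{2\dim T-s}(\bar T-D,\ \p\bar T-D)\cong H_{2\dim T-s}(T^{cl}-D,\ \p T^{cl}-D).
\]
The divisor $D$ is ample on $T^{cl}$, so the last pair consists of affine varieties. Therefore $H^s(T,D)=0$ for $s<\dim T$.

Consider the Mayer--Vietoris spectral sequence of mixed Hodge structures
\[
E_1^{r,i}=\bigoplus_{B\subset A,\ |B|=r}H^i\big(T\cap\{f_b=0,\ b\in B\}\big)\ \Longrightarrow\ H^{r+i}(T,D).
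\]
The term $E_2^{|A|,i}$ is the cokernel of $\bigoplus_aH^i(Z^a)\to H^i(Z)$. Since $|A|+i<\dim T$, it is killed by the incoming higher differentials. Their sources are subquotients of cohomology groups of degree $>i$ of smooth varieties, and so have weights $>i$. Thus the cokernel has no part of weight $i$. This means that $\bigoplus_aPH^i(Z^a)\to PH^i(Z)$ is onto, and (\ref{gysin}) gives $H^i(\bar Z)\subset R$.

Consequently $R^\perp$ is a Hodge substructure of $H^\delta(\bar Z)$. Its elements restrict to zero on the boundary divisors. Hence they are primitive for an ample toric divisor. By the Hodge--Riemann relations the intersection form is non-degenerate on $R^\perp$, which gives the direct sum.

By the dual of (\ref{gysin}), the top weight quotient of $H_\delta(Z)=H_c^\delta(Z)$ is the subspace of $H^\delta(\bar Z)$ orthogonal to the Gysin images. Likewise the top weight quotient of $H_\delta(Z^a)=H_c^{\delta+2}(Z^a)$ embeds in $H^{\delta+2}(\bar Z^a)$. So $R^\perp$ is the kernel of the map induced by $H_\delta(Z)\to\bigoplus_aH_\delta(Z^a)$ on the top weight quotients. Passing to a graded piece of the weight filtration is exact. Therefore $R^\perp$ is the image of the kernel, that is, of the vanishing cycles. $\square$

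\medskip

{\bf Proposition 1.2.} {\em The classes $\gamma\times\alpha$ span $H(Y)$.}

{\em Proof.} Each sector of $Y$ has the cohomology of a stratum $Y\cap X_\sigma$. Let $Y_\sigma^\circ$ be its part in the open orbit of $X_\sigma$. For each $A$ let $\theta(A)=(A,F)$ be the face whose normal cone is the smallest one containing $\sigma$. The orbit projects onto $T_{\theta(A)}$, and its intersection with $Y_A$ is the product of $Z_{\theta(A)}$ with a torus.

A torus factor does not change $PH^*$. Apply Proposition 1.1 to $A=\{1,\dots,l\}$, then to the sets obtained by omitting one index, and so on. We find that $PH^*(Y_\sigma^\circ)$ is spanned by the pull-backs of the Poincar\'e duals of vanishing cycles $\gamma$ on the $Z_{\theta(A)}$. Such a pull-back is the restriction of the class $\gamma\times[X_\sigma\cap U_{\theta(A)}]$, formed on $Y\cap X_\sigma$.

By transversality, Gysin maps between the strata of $Y$ take classes of this form to classes of the same form. The proposition follows from (\ref{gysin}) by induction on $\dim X_\sigma$. $\square$

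\medskip

{\bf 2. Systems of correspondences.}
In this section $X$, $Y$, $Y_A$, $U_\theta$ stand for the disjoint unions of their sectors. The $\cL_a$ come from the coarse space, so $Y_A$ is still the transversal zero locus of the $f_a$, $a\in A$. Chow groups have rational coefficients. The involution and the constant weights entering the orbifold pairing and correlators will be absorbed into the cycles.

On $X\times_{X_B}X$ the two pull-backs of $f_a$ agree for $a\in B$. For $A\subset B$ let $f_A^!$ denote intersection with the pseudo-divisors $f_a=0$, $a\in A$, in the sense of \cite{Fu}. It takes cycle classes on $X\times_{X_B}X$ to cycle classes on $Y_A\times_{X_B}Y_A$. Let $i_B:Y\to Y_B$ be the inclusion.

A {\em system} $\Gamma$ is a collection of classes $\Gamma_B\in A_*(X\times_{X_B}X)$, one for each $B\subset\{1,\dots,l\}$. It defines operators $\Gamma^Y$ on $H(Y)$ and $\Gamma^X$ on $H(X)$:
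\[
\lan\eta',\Gamma^Y\eta\ran=\sum_B\int_{f_B^!\Gamma_B}i_{B*}\eta'\boxtimes i_{B*}\eta,\qquad
\lan\phi',\Gamma^X\phi\ran=\sum_B\int_{\Gamma_B}e_B\phi'\boxtimes\phi .
\]
The {\em unit system} consists of the diagonal for $B=\{1,\dots,l\}$ and of zero for other $B$. Both of its operators are the identity.

The restriction $H(X)\to H(U_\theta)$ is onto, since the target is spanned by strata. The map $\alpha\mapsto e_A\alpha$ identifies $H_\theta$ with a subspace $e_AH_\theta$ of $H(U_\theta)$.

\medskip

{\bf Proposition 2.1.} {\em Let $\Gamma$ be a system and $\theta=(A,F)$ a face.

{\rm (a)} The operator $\Gamma^X$ induces an operator $\Gamma^\theta$ on $H(U_\theta)$, which preserves $e_AH_\theta$.

{\rm (b)} Let $\gamma\times\alpha$ belong to $\theta$, and $\gamma'\times\alpha'$ to a face $\theta'=(A',F')$. Then
\[
\lan\gamma'\times\alpha',\Gamma^Y(\gamma\times\alpha)\ran=
\begin{cases}(\gamma'\cdot\gamma)\,\lan\alpha',\Gamma^\theta(e_A\alpha)\ran,&\theta'=\theta,\\ 0,&\theta'\ne\theta.\end{cases}
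\]}

{\em Proof.} Write $U$, $T$, $Z$ for $U_\theta$, $T_\theta$, $Z_\theta$, and $U_0$ for the affine toric variety over which $U$ is projective. The open set $U\times T$ is the preimage of the chart $U_0\times T$ of $X_A$. Over this chart $X\times_{X_A}X$ equals $(U\times_{U_0}U)\times T$.

Let $B\supset A$, and regard $\Gamma_B$ as a class on $X\times_{X_A}X$. Every cycle class on a product with a torus is pulled back from the other factor. So over the chart
\begin{equation}\label{product}
\Gamma_B=G_B\times[T],\qquad G_B\in A_*(U\times_{U_0}U),
\end{equation}
where $G_B$ is the Gysin restriction of $\Gamma_B$ to a point of $T$.

(a) For $\alpha'\in H_c(U)$ let $\phi'\in H(X)$ be dual to the cycle $\alpha'\times\text{point}$. Pairing with $\phi'$ amounts to restricting to $U$ and pairing with $\alpha'$. We have $v_a\phi'=0$ for $a\in A$, so only the sets $B\supset A$ contribute to $\lan\phi',\Gamma^X\phi\ran$. By (\ref{product}),
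\begin{equation}\label{theta}
\lan\alpha',(\Gamma^X\phi)|_U\ran=\sum_{B\supset A}\int_{G_B}e_B\alpha'\boxtimes\phi|_U .
\end{equation}
The right side depends only on $\phi|_U$. This defines $\Gamma^\theta$.

Now take $\phi|_U=e_A\alpha$. For $b\in B$ the two pull-backs of $v_b$ act equally on $\Gamma_B$, hence on $G_B$. The $B$-th integral therefore equals $\int_{G_B}e_A\alpha'\boxtimes e_B\alpha$. It vanishes whenever $e_A\alpha'=0$ in $H(U)$. The annihilator of all such $\alpha'$ is $e_AH_\theta$, so $\Gamma^\theta(e_A\alpha)$ lies in $e_AH_\theta$.

(b) Let $\zeta\in H(Y_A)$ and $\zeta'\in H(Y_{A'})$ be dual to the two product cycles. Let $a\in A$. The cycle $\gamma$ bounds in $Z^a$, and $U^c\times Z^a\subset Y_{A-a}$. So the Gysin image of $\zeta$ in $Y_{A-a}$ is zero. By transversal base change,
\begin{equation}\label{dies}
\zeta|_{Y_B}\ \text{ has zero Gysin image in }Y_{B-a}\quad\text{for all }B\supset A,\ a\in A.
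\end{equation}
The same holds for $\zeta'$ and $A'$.

Applying (\ref{dies}) to $Y$ itself, we see that $i_{B*}(\gamma\times\alpha)=0$ unless $B\supset A$. Hence only the sets $B\supset A\cup A'$ contribute, and the $B$-th term is
\[
\int_{f_B^!\Gamma_B}e_B\zeta'\boxtimes e_B\zeta .
\]
Suppose that $a\in A-A'$. The cycle $f_B^!\Gamma_B$ is cut out of $f_{B-a}^!\Gamma_B$ by the equation $f_a=0$ on the second factor, and $\zeta'$ is defined on $Y_{B-a}$. By the projection formula and (\ref{dies}) the term vanishes. The case $a\in A'-A$ is symmetric.

So let $A=A'$. The equations with indices in $B-A$ can be replaced by their classes $v_b$ on the second factor. The term becomes
\[
\int_{f_A^!\Gamma_B}e_B\zeta'\boxtimes e_A\zeta .
\]
This is an intersection number in $Y_A\times Y_A$. The algebraic cycle lies over the diagonal of $X_A$, and the other cycle is compact and lies over $T_{\theta'}\times T_\theta$. If $F'\ne F$ they are disjoint.

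Let $F'=F$. The number can then be computed inside $(U\times T)^2$. There the $\cL_a$, $a\in A$, are trivialized by monomials, and $f_a=f_a^0+f_a^1$. Here $f_a^0$ is the function on $T$ occurring in the equations of $Z$, and $f_a^1$ vanishes on $U^c\times T$. The zero loci of the functions $f_a^0+\epsilon f_a^1$, $\epsilon\in\CC$, all contain $U^c\times Z$. They form a smooth family near this set, because the differentials along $T$ are independent on it. The compact cycles stay fixed in this family, while the algebraic cycles cut out of $\Gamma_B$ vary in it. Thus the intersection number does not depend on $\epsilon$.

At $\epsilon=0$ the zero locus is $U\times Z$. By (\ref{product}) the algebraic cycle is the product of $G_B$ with the diagonal of $Z$. The classes $v_b$ are pulled back from $U$. Hence the term equals
\[
(\gamma'\cdot\gamma)\int_{G_B}e_B\alpha'\boxtimes e_A\alpha .
\]
It remains to sum over $B$ and compare with (\ref{theta}). $\square$

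\medskip

{\bf Corollary 2.2.} {\em Theorem {\rm 0.1(a)} holds. For every system, $\Gamma^Y=\bigoplus_\theta1\otimes\Gamma^\theta$, where $\Gamma^\theta$ acts on $H_\theta\cong e_AH_\theta$.}

{\em Proof.} Consider the sum over all faces of the tensor products of the space of vanishing cycles with $H_c(U_\theta)$. It maps onto $H(Y)$ by Proposition 1.2. Proposition 2.1(b) for the unit system shows that the pairing of $H(Y)$ pulls back to the orthogonal sum of the product forms. That pairing is non-degenerate, so the kernel of the map is the kernel of this sum of forms. This proves the first claim. The second is then a restatement of Proposition 2.1(b). $\square$

\medskip

{\bf 3. Two-point correlators.}
Let $\cM$ be a moduli space of genus $0$ stable maps to $X$ with at least two marked points. The spaces $H^0(C,\cL_a)$ form a vector bundle $\cE_a$ on $\cM$, and $f_a$ induces a section of it. These sections cut out the space of stable maps to $Y$. Its virtual class is obtained by applying their localized Euler class $e_{loc}$ to $[\cM]^{vir}$ (see \cite{KKP}, and \cite{Ir} for orbifolds). Evaluation at the $i$-th marked point is a surjection $\cE_a\to\ev_i^*\cL_a$. We denote its kernel by $\cE_a^{(i)}$.

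\medskip

{\bf Proposition 3.1.} {\em For every $\mu\in A_*(\cM)$ there is a system $\Gamma$ such that
\[
\int_{e_{loc}\cap\mu}\ev_1^*\eta'\,\ev_2^*\eta=\lan\eta',\Gamma^Y\eta\ran,\qquad
\int_\mu\prod_ae(\cE_a^{(2)})\,\ev_1^*\phi'\,\ev_2^*\phi=\lan\phi',\Gamma^X\phi\ran
\]
for all $\eta,\eta'\in H(Y)$ and $\phi,\phi'\in H(X)$.}

{\em Proof.} We may assume that $\mu$ is the push-forward of the fundamental class of an irreducible projective variety $W$. We work on $W$, which we are free to blow up.

Let $W_a\subset W$ be the zero scheme of the evaluation map $\cE_a^{(2)}\to\ev_1^*\cL_a$. Consider the chain of components joining the first two marked points of a stable map. If $\cL_a$ has positive degree on the chain, then it has a section there which vanishes at the second point and not at the first. This section extends to the whole tree, since all degrees are non-negative. Hence at the points of $W_a$ the chain has $\cL_a$-degree zero. At the points of $\bigcap_{a\in B}W_a$ it is therefore contracted by $\pi_B$. So $(\ev_1,\ev_2)$ maps this set into $X\times_{X_B}X$.

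After blowing up, each $W_a$ is either a Cartier divisor or all of $W$. In the first case there is an exact sequence of vector bundles
\[
0\to\cK_a\to\cE_a^{(2)}\to\ev_1^*\cL_a(-W_a)\to0,
\]
and we put $P_a=e(\cK_a)$, $Q_a=-e(\cK_a)\,W_a$. In the second case put $P_a=0$, $Q_a=e(\cE_a^{(2)})$. In both cases the operation $Q_a$ produces classes supported on $W_a$, and
\[
e(\cE_a^{(2)})=P_a\,\ev_1^*v_a+Q_a .
\]
Define
\[
\Gamma_B=(\ev_1,\ev_2)_*\Big(\prod_{a\notin B}P_a\prod_{a\in B}Q_a\cap[W]\Big).
\]
The second formula of the proposition follows by expanding the product over $a$.

For the first formula we repeat the computation with supports. Let $\Theta_a^i$ be the pseudo-divisor $\ev_i^*f_a=0$. Localized Euler classes are multiplicative in exact sequences, so we may begin by intersecting with $\Theta_a^2$. On its support the section $f_a$ takes values in $\cE_a^{(2)}$.

In the first case, the image of this section in $\ev_1^*\cL_a(-W_a)$, multiplied by the equation of $W_a$, equals $\ev_1^*f_a$. The pseudo-divisor of the image is thus $\Theta_a^1-W_a$, both terms being supported on the zero set of $\ev_1^*f_a$. The remaining factor is the localized Euler class of $\cK_a$, and we may forget its support. In the second case $\ev_1^*f_a$ already vanishes, and we may forget the support of the Euler class of $\cE_a^{(2)}$.

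Hence the push-forward of $e_{loc}\cap[W]$ to $(\ev_1,\ev_2)^{-1}(Y\times Y)$ equals
\[
\prod_a\Theta_a^2\,(P_a\Theta_a^1+Q_a)\cap[W].
\]
Expand the product and push it forward to $Y\times Y$. The term with $Q_a$ chosen for $a\in B$ is the Gysin pull-back of $f_B^!\Gamma_B$ under $Y\times Y\to Y_B\times Y_B$. The projection formula completes the proof. $\square$

\medskip

Introduce the equivariant parameter $\lambda$ of the circle acting on the fibres of the $\cL_a$. For $\tau\in H(X)[\lambda][[q,x]]$ vanishing at $q=x=0$, define two operators $S^{(1)},S^{(2)}$ on $H(X)$ by
\[
\lan\phi',S^{(i)}\phi\ran=\lan\phi',\phi\ran+\sum_{(d,r)\ne(0,0)}\frac{q^d}{r!}
\int_{[X_{0,r+2,d}]^{vir}}\prod_ae_\lambda(\cE_a^{(i)})\,\frac{\ev_1^*\phi'}{\h-\psi_1}\,\ev_2^*\phi\prod_{s=3}^{r+2}\ev_s^*\tau .
\]
Their coefficients are polynomial in $\lambda$ and $1/\h$. The first is the analogue of $S_\tau$ in the theory of $X$ twisted by the Euler class. With ${\bf e}=\prod_a(v_a+\lambda)$ we have
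\begin{equation}\label{conj}
{\bf e}\,S^{(1)}=S^{(2)}\,{\bf e}.
\end{equation}

{\bf Corollary 3.2.} {\em At $\lambda=0$ the operator $S^{(2)}$ induces an operator $S'_\theta$ on each $H(U_\theta)$, which preserves $e_AH_\theta$. Let $S_\theta$ be the corresponding operator on $H_\theta$. Then $S_{\tau|_Y}=\bigoplus_\theta1\otimes S_\theta$.}

{\em Proof.} All classes in $H(X)$ are algebraic. So Proposition 3.1 applies to each coefficient, with $\mu$ the virtual class capped with a power of $\psi_1$ and with the insertions of $\tau$. The constant term corresponds to the unit system. Now use Proposition 2.1(a) and Corollary 2.2. $\square$

\medskip

{\bf 4. Restriction of the series.}
Let $I_k^\lambda$ be the series $(*)$ with each $v_a$ replaced by $v_a+\lambda$. We use the known mirror theorem in the following form \cite{Gi,CG,CCIT1,CCIT2}. For every $\Xi$ the series $I_0^\lambda$ defines a point on the Lagrangian cone of the twisted theory. In other words,
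\begin{equation}\label{known}
I_0^\lambda=S^{(1)}w,\qquad w\in H(X)[\lambda,\h][[q,x]],
\end{equation}
for a unique $\tau$, with $\tau=0$ and $w=1$ at $q=x=0$. The dependence on $\lambda$ is polynomial because $\tau$ and $w$ are found recursively from the coefficients of $\h^s$, $s\ge-1$, in this equation. The restriction of $\tau$ to $Y$ at $\lambda=0$ is the mirror map. From now on $\tau$ is this class.

Let $\p_a$ be the derivation with $\p_aq^d=(v_a\cdot d)q^d$ and $\p_ax=0$. Put $\hat v_a=v_a+\lambda+\h\p_a$. The quantum differential equation and (\ref{conj}) give
\begin{equation}\label{qde}
\hat v_a\circ S^{(2)}=S^{(2)}\circ(\h\p_a+\Omega_a).
\end{equation}
Here $\Omega_a$ does not depend on $\h$, and it equals $v_a+\lambda$ at $q=x=0$.

For $c\in\ZZ_{\ge0}^l$ let $\Psi_{k,c}$ be obtained from $I_k^\lambda$ by the replacement
\[
\prod_{s=1}^{L_a}(v_a+\lambda+s\h)\ \longmapsto\ \prod_{s=0}^{L_a+c_a-1}(v_a+\lambda+s\h),\qquad a=1,\dots,l.
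\]
The next statement is a form of quantum Serre duality (compare \cite{CG,IMM}).

\medskip

{\bf Proposition 4.1.} {\em The series $(S^{(2)})^{-1}\Psi_{k,c}$ has no negative powers of $\h$.}

{\em Proof.} Adjoin $k$ to $\Xi$ if necessary, apply $\h\,\p/\p x_k$ to (\ref{known}), and set the adjoined variable to zero. The left side becomes $I_k^\lambda$. By the quantum differential equation, $(S^{(1)})^{-1}I_k^\lambda$ has no negative powers of $\h$.

Put $w'=(S^{(2)})^{-1}\Psi_{k,0}$. Its coefficients lie in $H(X)[\lambda,\h,\h^{-1}]$. Termwise we have $\hat v_1\cdots\hat v_l\Psi_{k,0}={\bf e}I_k^\lambda$. By (\ref{conj}) and (\ref{qde}),
\[
\prod_a(\h\p_a+\Omega_a)\,w'={\bf e}\,(S^{(1)})^{-1}I_k^\lambda .
\]
Suppose that $w'_{d,\nu}$ is a coefficient of lowest order containing negative powers of $\h$. The equation shows that $\prod_a(\lambda+v_a+L_a\h)\,w'_{d,\nu}$ contains none. But this multiplier is a monic polynomial in $\lambda$ with coefficients in $H^*(X)[\h]$. It therefore acts injectively on $\big(H(X)[\h,\h^{-1}]/H(X)[\h]\big)[\lambda]$. This contradiction proves the case $c=0$.

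In general $\Psi_{k,c}=\prod_a\prod_{s=0}^{c_a-1}(\hat v_a+s\h)\,\Psi_{k,0}$, and we apply (\ref{qde}) again. $\square$

\medskip

From here on $\lambda=0$.

\medskip

{\bf Proposition 4.2.} {\em Suppose that a term of $I_k$ has $\sigma\subset C_\theta$ and $L_a=0$ for all $a\in A$. Then $k\in C_\theta$. If $k\in C_\theta^\circ$, then $X_\sigma\cap U_\theta$ is compact.}

{\em Proof.} Let $C'$ be the smallest cone of the normal fan of $\Delta_A$ containing $\sigma$. It is a face of $C_\theta$. Add a linear function to $\sum_{a\in A}\varphi_a$ so as to get a function $\varphi\ge0$ which vanishes exactly on $C'$. Since $\varphi$ is linear on the cones of $\Sigma$, the definition of $D_j$ gives
\[
0=\sum_{a\in A}L_a=\sum_{\rho_j\notin\sigma}D_j\varphi(\rho_j)+\sum_\xi\nu_\xi\varphi(\xi)+\varphi(k).
\]
All summands on the right are non-negative, so $k\in C'$. If $k\in C_\theta^\circ$, then $C'=C_\theta$. In that case $\sigma$ meets $C_\theta^\circ$, which is the condition for compactness. $\square$

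\medskip

{\em Proof of Theorem} 0.1. Part (a) is in Corollary 2.2, and the splitting of $S_\tau$ is Corollary 3.2.

Let $k\in N\cap C_\theta^\circ$. Take $c_a=0$ for $a\in A$ and $c_b=1$ for $b\notin A$, and restrict $\Psi_{k,c}$ to $U_\theta$. The terms with $\sigma\not\subset C_\theta$ restrict to zero. So do the terms with $L_a>0$ for some $a\in A$, since they are divisible by $v_a$. What remains is
\[
\Psi_{k,c}|_{U_\theta}=e_A\,I_k^\theta .
\]
By Proposition 4.1 the series $(S'_\theta)^{-1}(e_AI_k^\theta)=e_AS_\theta^{-1}I_k^\theta$ has no negative powers of $\h$. Hence neither has $S_\theta^{-1}I_k^\theta$.

Consider a compact stratum $X_\sigma\cap U_\theta$ in the sector $\sum r_j\rho_j$, where $0\le r_j<1$. It is the constant term of $I_k^\theta$ for
\[
k=\sum_jr_j\rho_j+\sum_{\rho_j\in\sigma,\ r_j=0}\rho_j\ \in\ C_\theta^\circ .
\]
These strata span $H_\theta$, and $S_\theta=1$ at $q=x=0$. So the series $S_\theta^{-1}I_k^\theta$ generate $H_\theta[\h][[q,x]]$. $\square$

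\medskip

{\bf 5. Dual faces.}
We now assume the hypotheses of Theorem 0.2. Let $\varepsilon_a$ be the standard basis of $\ZZ^l$. The {\em Cayley cone} of the $\Delta_a$ is spanned by the polytopes $\Delta_a\times\varepsilon_a$. Its faces correspond to our faces $\theta=(A,F)$ and have dimension $r_\theta=\dim F+|A|$. The dual cone is
\[
\{(k,h)\in N_{\mathbb R}\oplus\mathbb R^l:\ h_a\ge\varphi_a(k)\ \text{for all }a\},
\]
and we grade it by $|h|=\sum h_a$. By \cite{BB1} it is the Cayley cone of the $\nabla_a$. We obtain a bijection $\theta\mapsto\theta^*=(A^*,F^*)$ between the faces for $Y$ and those for $Y^\vee$. As a cone,
\[
\theta^*=\{(k,h):\ k\in C_\theta,\ \ h_a=\varphi_a(k)\ (a\in A),\ \ h_b\ge\varphi_b(k)\ (b\notin A)\},
\]
and $r_\theta+r_{\theta^*}=n+2l$. The spaces $V_{\theta^*}$ and $H_{\theta^*}$ refer to $Y_y^\vee$.

We use the following theorem of Batyrev \cite{Ba}, in the form given in \cite{St,KM}. Let $K$ be a cone of dimension $r\ge1$ over a lattice polytope placed in degree $1$. Let $g$ be a non-degenerate element of degree $1$ in the semigroup ring $\CC[K]$, and $Z_g$ its zero set in the corresponding torus $T_K$ of dimension $r-1$. For a linear function $\ell$ put $\p_\ell t^b=\ell(b)t^b$. Then
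\[
\cB:=\CC[K]\Big/\sum_\ell\big(\p_\ell+(\p_\ell g)\big)\CC[K]\ \cong\ H^{r-1}(T_K,Z_g;\CC),
\]
and the dimension of this space is the normalized volume of the polytope. The Gauss--Manin derivative along a coefficient $y$ of $g$ is $\p/\p y+\p g/\p y$. The monomials of degree $\le i$ span $F^{r-1-i}\cB$. The interior monomials span the weight subspace $W_{r-2}\cB$.

We apply this to $K=\theta^*\ne0$. For $g$ we take the part of $-\sum_at^{\varepsilon_a}g_a$ supported on $\theta^*$. The next statement is a version of the Cayley trick.

\medskip

{\bf Proposition 5.1.} {\em The variations of Hodge structure $W_{r-2}\cB$ and $V_{\theta^*}\otimes\CC$ are isomorphic after a Tate twist. Both Hodge indices on the first exceed those on the second by $|A^*|-1$.}

{\em Proof.} Use the notation $\bar T$, $\bar Z$, $\bar Z^a$, $R$ of Section 1 for the face $\theta^*$, and put $s=|A^*|$. Compactify $T_K$ to the toric $\mathbb P^{s-1}$-bundle $P\to\bar T$ with fibre coordinates $t^{\varepsilon_a}$, $a\in A^*$. Let $\tilde Z\subset P$ be the closure of $Z_g$. Let $\tilde R\subset H^*(\tilde Z)$ be spanned by the boundary classes and the classes restricted from $P$. The exact sequence of the pair and Proposition 1.1 give $W_{r-2}\cB=(H^*(\tilde Z)/\tilde R)\otimes\CC$. This settles the case $s=1$.

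For $s\ge2$ the fibres of $\tilde Z\to\bar T$ are hyperplanes $\mathbb P^{s-2}$, except over $\bar Z$, where they are all of $\mathbb P^{s-1}$. Restriction to $P|_{\bar Z}$ followed by integration along the fibres is a map $H^*(\tilde Z)\to H^{*-2(s-1)}(\bar Z)$. By the Leray spectral sequence it is onto, and its kernel consists of classes restricted from $P$. It takes all classes restricted from $P$ to classes restricted from $\bar T$.

Apply the same description to the boundary divisors of $\tilde Z$. The Gysin images of those lying over $\p\bar T$ map onto the boundary classes of $\bar Z$. The Gysin image of the divisor $t^{\varepsilon_a}=0$ maps onto the classes restricted from $\bar Z^a$. Hence $H^*(\tilde Z)/\tilde R\cong H^*(\bar Z)/R$, compatibly with the variation of $y$. $\square$

\medskip

Let $H_\theta^i\subset H_\theta\otimes\CC$ consist of the $\alpha$ for which $e_A\alpha$ has degree $2i$. Give $H_\theta\otimes\CC$ the connection which $e^{p\log q}S_\theta$, at $\h=1$, transforms into the trivial one. By Theorem 0.1 the quantum connection of $Y$ is the sum of these connections, with constant multiplicity spaces $V_\theta$.

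\medskip

{\bf Proposition 5.2.} {\em The series $S_\theta$ converges for small $(q,x)$. There is a flat isomorphism $H_\theta\otimes\CC\cong V_{\theta^*}\otimes\CC$ which takes $\bigoplus_{j\le i}H_\theta^j$ to $F^{\,r_{\theta^*}-|A^*|-i}$.}

{\em Proof.} If $\theta^*=0$, then $U_\theta$ is a point, $I_0^\theta=1$, and both sides are constant of rank one. Let $\theta^*\ne0$.

Give $\h$ degree $1$, give $q$ and $x$ degree $0$, and halve the cohomological degrees. Then $\Psi_{k,c}$ is homogeneous of degree $|h|$, where $h=\varphi(k)+c$ and $\varphi=(\varphi_a)$. These homogeneous $\Gamma$-series converge for small $(q,x)$; see \cite{BH,Ir}.

Choose vectors $k\in N\cap C_\theta$ with all $\kappa_j(k)\le1$ so that the constant terms of the $\Psi_{k,0}|_{U_\theta}$ form a basis of $H(U_\theta)$. By Proposition 4.1 the matrix of these series is $S'_\theta W$, where $W$ has no negative powers of $\h$. The factorization is unique, so both factors are homogeneous. At $\h=1$ the operator $S'_\theta-1$ therefore raises the degree, and $W$ does not raise it. We thus have the block triangular decomposition of a convergent matrix close to the identity. Hence both factors converge.

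For a lattice point $b=(k,h)$ of the dual cone put
\[
\Phi_b=\prod_jy_j^{u_j-\kappa_j(k)}\ \Psi_{k,\,h-\varphi(k)}\big|_{U_\theta,\ \h=1}.
\]
In terms of $y$, the monomials of this series are $\prod y_j^{u_j+D_j}\prod y_\xi^{\nu_\xi}$, subject to $\sum D_j\rho_j+\sum\nu_\xi\xi=-k$. The $a$-th product has $h_a+\sum D_j\varphi_a(\rho_j)+\sum\nu_\xi\varphi_a(\xi)$ factors. Write $b_\rho=(\rho,\varphi(\rho))$. Termwise differentiation gives
\[
\frac{\p\Phi_b}{\p y_\rho}=\Phi_{b+b_\rho},\qquad
\ell(b)\Phi_b+\sum_\rho\ell(b_\rho)\,y_\rho\Phi_{b+b_\rho}-\sum_a\ell(\varepsilon_a)\Phi_{b+\varepsilon_a}=0
\]
for every linear function $\ell$. In the second identity we used $\sum u_j\rho_j=0$ and $v_a=\sum\varphi_a(\rho_j)u_j$.

Since $v_a|_{U_\theta}=0$ for $a\in A$, Proposition 4.2 shows that $\Phi_b=0$ unless $b\in\theta^*$. The two identities then say that $t^b\mapsto\Phi_b$ is a well defined flat map from $\cB$ to the trivial bundle with fibre $H(U_\theta)\otimes\CC$. Compose it with $(e^{p\log q}S'_\theta)^{-1}$.

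By homogeneity and Proposition 4.1, the monomials of degree $\le i$ go to classes of degree $\le i$. They span all such classes, because $W$ is invertible and does not raise the degree. In particular the composite is onto.

The dimension of $H(U_\theta)$ is the sum of the multiplicities of the maximal cones of its fan. Lift these cones by $\varphi$ and adjoin the $\varepsilon_b$, $b\notin A$. This triangulates $\theta^*$ by cones with the same multiplicities and with generators of degree $1$. So $\dim H(U_\theta)=\dim\cB$, and the composite is a filtered flat isomorphism.

A point $b=(k,h)$ is interior to $\theta^*$ exactly when $k\in C_\theta^\circ$ and $h_{b'}>\varphi_{b'}(k)$ for all $b'\notin A$. Then $\Phi_b$ takes values in $e_AH_\theta\otimes\CC$ by Proposition 4.2. By Theorem 0.1(b) the images of these monomials span this subspace. Hence $W_{r-2}\cB$ is identified with $H_\theta\otimes\CC$, and Proposition 5.1 finishes the proof. $\square$

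\medskip

{\em Proof of Theorem} 0.2. Let $V_\theta^j$ be the Hodge component of $V_\theta\otimes\CC$ of type $(r_\theta-|A|-j,\ j-|A|)$. Its dimension is the same for all general $f_a$. Proposition 5.2 with $Y$ and $Y^\vee$ interchanged gives $\dim V_\theta^j=\dim H_{\theta^*}^j$. Choose a linear isomorphism between these two constant spaces. Tensoring it with the isomorphism of Proposition 5.2, we get flat isomorphisms
\[
V_\theta^j\otimes H_\theta\ \cong\ V_{\theta^*}\otimes H_{\theta^*}^j .
\]

By Theorem 0.1 the left sides add up to $H(Y)\otimes\CC$ with the quantum connection. By Theorem 0.1(a) for $Y_y^\vee$ the right sides add up to $H(Y_y^\vee)\otimes\CC$. The latter decomposition is defined by products with fixed algebraic cycles. It therefore respects the Gauss--Manin connection and, up to the shifts below, the Hodge types.

It remains to compare these types. A class in $H_\theta^i$ has degree $2(i-l+|A|)$. So $V_\theta^j\otimes H_\theta^i$ has type
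\[
(p,\ p+e)=(r_\theta-l+i-j,\ \ i+j-l),\qquad e=2j-r_\theta .
\]
By the same formula $V_{\theta^*}^i\otimes H_{\theta^*}^j$ has type $(r_{\theta^*}-l+j-i,\ i+j-l)$. This equals $(n-p,\ p+e)$, because $r_\theta+r_{\theta^*}=n+2l$. Summing over all $(\theta,j)$ with $2j-r_\theta=e$ gives the required filtered isomorphism. $\square$

\end{document}
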